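\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ve}{\varepsilon}
\newcommand{\X}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Simple modules of type $D_n$]
{$t$--analogs of $q$--characters of simple modules of quantum affine algebras of type $D_n$}
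\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We write the $t$--analog of the $q$--character of every simple module of type $D_n$ as a sum over interlacing patterns, and show that the decomposition polynomials are Kazhdan--Lusztig--Vogan polynomials of unitary groups. For a class containing all Kirillov--Reshetikhin modules, each coefficient is an explicit power of $t+t^{-1}$. We deduce the decomposition of Jacobi--Trudi determinants into simple characters. This proves the conjecture of Nakai and Nakanishi that they are $q$--characters of modules, and corrects their prediction about irreducibility.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be of type $D_n$ with $n\ge4$, and let $q\in\C^*$ have infinite order. The Grothendieck ring of finite dimensional modules over the quantum loop algebra $\mathbf U_q(\mathbf L\g)$ has two bases indexed by dominant monomials $m$: the standard modules $M(m)$ and the simple modules $L(m)$. Nakajima \cite{N1} defined a $t$--analog $\chi_{q,t}$ of the $q$--character $\chi_q$ of \cite{FR}. In \cite{N2} he wrote $\chi_{q,t}(M(m))$ as a sum over tableaux, for types $A_n$ and $D_n$. To pass from there to $L(m)$ one must still run a recursion of Kazhdan--Lusztig type.

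In type $A$ this step is well understood. The decomposition numbers are given by Kazhdan--Lusztig polynomials of symmetric groups \cite{Ar} (see \cite{Li} for $\chi_{q,t}$). In types $A$ and $B$, the snake modules of Mukhin--Young \cite{MY} have closed, multiplicity free $q$--characters.

Less has been known in type $D$, where multiplicities occur already for fundamental modules. Further formulas for those are in \cite{CM,TDL}. For Kirillov--Reshetikhin modules there are the $T$-system recursion \cite{N3} and a formula by Euler characteristics of quiver Grassmannians \cite{HL3}. Nakai--Nakanishi \cite{NN} expanded the Jacobi--Trudi determinant of a skew diagram as a positive sum over tableaux. For rectangles these determinants solve the $T$-system (see \cite{TK}), so this gives Kirillov--Reshetikhin characters at $t=1$. For general diagrams, their relation to modules was left as a conjecture.

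In this paper we extend the type $D_n$ theorem of \cite{N2} from standard modules to simple modules. There are three results.

First, we encode dominant monomials by clans $\gamma$, which label the orbits of a product of two general linear groups on a flag variety. For every simple module we obtain
\[
 \chi_{q,t}(L(m_\gamma))=\sum_N a_{N\gamma}(t)\,m_N ,
\]
where $N$ runs over interlacing patterns and $a_{N\gamma}(t)\in\Z_{\ge0}[t^{\pm1}]$ is a multiplicity in the Hecke module of Lusztig--Vogan. The decomposition polynomials of all standard modules are Kazhdan--Lusztig--Vogan polynomials of unitary groups (Theorem~\ref{thm:all}).

Second, we evaluate the coefficients for a class of clans which we call ladders. The result is
\[
 \chi_{q,t}(L(m_\gamma))=\sum_N (t+t^{-1})^{l(N)}\,m_N ,
\]
where $N$ runs over an explicit set of patterns, $l(N)$ counts certain regions of $N$, and the monomials $m_N$ are distinct (Theorem~\ref{thm:ladder}). Ladders include the Kirillov--Reshetikhin modules of every node and level. They also include all monomials $\prod_jY_{r_j,q^{k_j}}$ with $r_j\le n-2$ and $k_{j+1}-k_j\ge|r_{j+1}-r_j|+2$, $k_j\equiv r_j \bmod 2$. For clans other than ladders we do not obtain a closed form of the coefficients.

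Third, we decompose the Jacobi--Trudi determinants into simple characters (Theorem~\ref{thm:JT}). It was conjectured in \cite[\S2]{NN} that the determinant is the $q$--character of a module if all columns have height at most $n$. We prove this. It was also expected there that the module is simple if the diagram is connected and the heights are at most $n-1$. This fails for every $n\ge4$, and we give the exact criterion (Corollary~\ref{cor:JT}).

Several ideas come from earlier work. Orbit closures of type $D$ quivers were related to spherical varieties by Bobi\'nski--Zwara \cite{BZ} and to clans by Kinser--Rajchgot \cite{KR}. By \cite{HL2} these orbit closures govern a subcategory generated by finitely many fundamental modules. Our construction is different and covers the whole category. Reading superposed paths as elements of a Hecke or Temperley--Lieb algebra is the method of Rhoades--Skandera \cite{RS1,RS2} in type $A$. Our condition on regions was suggested by the parity rule in \cite{NN}.

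For an assertion $S$, the symbol $(S)$ stands for its truth value, $1$ or $0$. We put $[2]=t+t^{-1}$ and identify the signs $\pm$ with $\pm1$.

\section{$t$--analogs of $q$--characters}

The vertices $1,\dots,n-2$ of the Dynkin diagram form a chain, and $n-1$ and $n$ are joined to $n-2$. We abbreviate $Y_{i,q^k}$ to $Y_{i,k}$ and put
\[
 A_{i,k}=Y_{i,k-1}Y_{i,k+1}\prod_{j\sim i}Y_{j,k}^{-1},\qquad
 A^{-v}=\prod_{i,k}A_{i,k}^{-v_{i,k}} .
\]
The $A_{i,k}$ are algebraically independent. Let $u_{i,k}(m)$ be the exponent of $Y_{i,k}$ in a monomial $m$. We call $m$ \emph{dominant} if all $u_{i,k}(m)\ge0$, and write $m'\le m$ if $m'=mA^{-v}$ with $v\ge0$.

We only use the $Y_{i,k}$ with $k\equiv\min(i,n-1)\bmod2$. Nothing is lost, since any simple module is a tensor product of spectral shifts of modules of this kind \cite[\S3]{HL1}. For $k\equiv n-1\bmod 2$ we rename the spin variables:
\[
 (Z^+_k,Z^-_k)=
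 \begin{cases}
 (Y_{n,k},Y_{n-1,k})&\text{if $k\equiv n-1\bmod4$},\\
 (Y_{n-1,k},Y_{n,k})&\text{if $k\equiv n+1\bmod4$}.
 \end{cases}
\]
Thus $Z^\ve_{k-1}$ and $Z^{-\ve}_{k+1}$ belong to the same vertex. We also put $\bar Y_{0,k}=1$, $\bar Y_{i,k}=Y_{i,k}$ for $1\le i\le n-2$, and $\bar Y_{n-1,k}=Z^+_kZ^-_k$.

Consider graded modules $\bigoplus V_{i,k}$ over the preprojective algebra of type $D_n$, where arrows lower $k$ by one. For a dominant $m$, let $I_m$ be the injective module whose socle has dimension $u_{i,k}(m)$ at $(i,k+1)$. If $m$ has weight $\lambda$, the ungraded dimension vector of $I_m$ is $\lambda-w_0\lambda$. Let $\Gr_v(I_m)$ be the variety of graded submodules of dimension $v$. Write $P_t$ for the Poincar\'e polynomial, and set
\[
 d(v,m)=\sum_{i,k}\bigl(v_{i,k+1}\,u_{i,k}(mA^{-v})+u_{i,k+1}(m)\,v_{i,k}\bigr).
\]
Let $\mathbf R_t$ be the free $\Z[t^{\pm1}]$-module with basis $\{M(m)\}$. The following is due to Nakajima \cite{N1}. We have replaced his graded quiver varieties $\mathfrak L^\bullet$ by quiver Grassmannians, using \cite[\S5 and Appendix A]{ST}.

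\begin{Theorem}\label{thm:known}
\textup{(1)} The map $\chi_{q,t}$ is $\Z[t^{\pm1}]$-linear on $\mathbf R_t$, and
\[
 \chi_{q,t}(M(m))=\sum_v t^{-d(v,m)}P_t(\Gr_v(I_m))\,mA^{-v}.
\]
At $t=1$ this is $\chi_q(M(m))$, which is multiplicative in $m$.

\textup{(2)} There is a unique $L(m)\in M(m)+\sum_{m'<m}t^{-1}\Z[t^{-1}]M(m')$ such that every coefficient of $\chi_{q,t}(L(m))$ is invariant under $t\mapsto t^{-1}$. At $t=1$ it is the class of the simple module.
\end{Theorem}

The version $\widetilde{\chi_{q,t}}$ used in \cite{N2} is obtained by omitting $t^{-d(v,m)}$.

\section{Patterns and clans}

\begin{Definition}
(1) A \emph{site} is a pair $(i,k)\in\Z^2$ with $0\le i\le n-1$ and $k-i$ odd. We call $i$ its \emph{column} and think of $k$ as its height.

(2) A \emph{pattern} $N$ is a bounded function from the sites to $\Z_{\ge0}$, vanishing for $k\gg0$, together with a decomposition $N(n-1,k)=N^+(k)+N^-(k)$ into integers, such that
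\[
 N(i,k)\ge N(i\pm1,k+1),\qquad N^\ve(k)\ge N^\ve(k+2)\ge0 .
\]
Its \emph{content} $\nu$ is given by $\nu_x=N(0,x-1)-N(0,x+1)$ for $x\in2\Z$. Its \emph{signature} is $(N^+(k),N^-(k))$ for $k\ll0$.

(3) The monomial of $N$ is
\begin{multline*}
 m_N=\prod_{i=1}^{n-2}\prod_k Y_{i,k}^{N(i-1,k)+N(i+1,k)-N(i,k-1)-N(i,k+1)}\\
 \times\prod_{\ve,k}(Z^\ve_k)^{N(n-2,k)-N^\ve(k+1)-N^{-\ve}(k-1)} .
\end{multline*}
\end{Definition}

There are finitely many patterns of a given content. Place the entry $N^\ve(k)$ at the vertex $(j,k)$ for which $Z^\ve_{k-1}=Y_{j,k-1}$. Then two patterns of the same content and signature satisfy
\begin{equation}\label{eq:A}
 m_{N'}=m_NA^{-(N'-N)} .
\end{equation}
The degree of $m_N$ in the $Z^+_k$ minus its degree in the $Z^-_k$ is the difference of the two entries of the signature. Hence a pattern is determined by its content and its monomial.

A \emph{path} is a sequence $p=(p_0,\dots,p_{n-1})$ with $p_0\in2\Z$ and $p_i-p_{i-1}=\pm1$. A path with a sign $\ve$ gives the pattern $N(i,k)=(p_i>k)$, $N^{-\ve}=0$. Its monomial is
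\begin{equation}\label{eq:path}
 U(p)\,Z^\ve_{p_{n-1}},\qquad\text{where}\quad
 U(p)=\prod_{i:\,p_i>p_{i-1}}\bar Y_{i-1,p_{i-1}}\bar Y_{i,p_i}^{-1}.
\end{equation}
Every pattern is a sum of such patterns, and $m_{N+N'}=m_Nm_{N'}$. Signed paths correspond to the spin columns of \cite[\S5]{N2}, with entry $i$ or $\overline i$ according as step $i$ goes down or up. So a pattern can be viewed as a tableau made of spin columns.

\begin{Definition}
A \emph{clan} $\gamma$ is a finite multiset of \emph{signs} $(x,\ve)$ and \emph{arcs} $[x,y]$, where $x,y\in2\Z$ and $x<y$. Its \emph{content} $\nu_x$ is the number of signs and ends of arcs at $x$. In its \emph{signature}, a sign $+$ counts $(1,0)$, a sign $-$ counts $(0,1)$, and an arc counts $(1,1)$.

The clan is \emph{short} if $y-x\le2n-2$ for all its arcs. In that case we set
\[
 m_\gamma=\prod_{(x,\ve)\in\gamma}Z^\ve_{x-n+1}\prod_{[x,y]\in\gamma}\bar Y_{r,x-r},
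 \qquad r=n-1-\frac{y-x}2 .
\]
\end{Definition}

Every dominant monomial is $m_\gamma$ for a unique short clan without arcs of length $2n-2$. It follows that a short clan is determined by $m_\gamma$ and its content.

Let $E=E^+\oplus E^-$ be a vector space of dimension $\sum\nu_x$, let $\theta$ act by $\pm1$ on $E^\pm$, and put $K=GL(E^+)\times GL(E^-)$. Let $\Fl_\nu$ be the variety of decreasing filtrations $F=(F_k)_{k\text{ odd}}$ of $E$ with $\dim F_{x-1}/F_{x+1}=\nu_x$.

The subspaces $E^\pm$ and $F_k$ of $E$ form a representation of a quiver of type $D$. By Gabriel's theorem, $(E,\theta,F)$ is a direct sum of the following objects, with unique multiplicities.
\begin{itemize}
\item $(x,\ve)$: here $E=\C$, $\theta=\ve$, and $F_k=E$ exactly for $k<x$.
\item $[x,y]$: here $E$ has a basis $f,\theta f$, and $F_k$ is $E$, $\C f$, $0$ for $k<x$, $x<k<y$, $y<k$ respectively.
\end{itemize}
So the $K$-orbits $\cO_\gamma\subset\Fl_\nu$ are indexed by the clans of content $\nu$ and signature $(\dim E^+,\dim E^-)$, as in \cite{MO,Ya}. The stabilizers are unit groups of algebras, hence connected. In the rest of this section all clans and patterns have this content and signature.

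For a pattern $N$, let $\X_N$ be the variety of families of subspaces $V(i,k)\subset E$ such that
\begin{itemize}
\item $\dim V(i,k)=N(i,k)$ and $V(i,k)\supset V(i\pm1,k+1)$;
\item $V(n-1,k)$ is $\theta$-stable, with eigenspaces of dimensions $N^\pm(k)$.
\end{itemize}
The last column ranges over a product of two flag varieties. Given column $i+1$, column $i$ ranges over a product of Grassmannians. Hence $\X_N$ is smooth, projective and irreducible, and
\begin{multline}\label{eq:dim}
 \dim\X_N=\sum_{\ve,k}N^\ve(k+2)\bigl(N^\ve(k)-N^\ve(k+2)\bigr)\\
 +\sum_{i=0}^{n-2}\sum_k\bigl(N(i,k)-N(i+1,k+1)\bigr)\bigl(N(i+1,k-1)-N(i,k)\bigr).
\end{multline}
Taking column $0$ gives a $K$-equivariant map $\pi_N\colon\X_N\to\Fl_\nu$.

It is convenient to give the site $(i,k)$ the coordinates
\[
 a=k+i,\qquad b=k+2n-2-i .
\]
Both are odd. The last column is $b=a$, and column $0$ is $b=a+2n-2$. For $F\in\Fl_\nu$ put
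\[
 V_{\min}(i,k)=F_a+\theta F_b,\qquad V_{\max}(i,k)=F_{b-2n+2}\cap\theta F_{a-2n+2}.
\]

\begin{Lemma}\label{lem:fibre}
Let $F\in\cO_\gamma$. If $\gamma$ is not short, then $\pi_N^{-1}(F)$ is empty for all $N$. If $\gamma$ is short, the dimensions of $V_{\min}$ form a pattern $N_\gamma$ with $m_{N_\gamma}=m_\gamma$, and
\[
 \pi_N^{-1}(F)\cong\Gr_{N-N_\gamma}(I_{m_\gamma}).
\]
Every nonempty $\Gr_v(I_{m_\gamma})$ arises in this way.
\end{Lemma}

\begin{proof}
Let $V\in\pi_N^{-1}(F)$. Following the inclusions along diagonals, we get $V(i,k)\supset F_a$ and $V(i,k)\supset V(n-1,b-n+1)\supset F_b$. The middle space is $\theta$-stable, so $V\supset V_{\min}$. In the same way $V\subset V_{\max}$.

In column $0$ this forces $\theta F_{k+2n-2}\subset F_k$ for all $k$, which says that $\gamma$ is short. Assume this from now on. Then $V_{\min}$ and $V_{\max}$ equal $F$ in column $0$, satisfy the required inclusions, and are $\theta$-stable in the last column. In particular $V_{\min}\subset V_{\max}$.

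Put $I=V_{\max}/V_{\min}$. Split its last column into eigenspaces $I^\ve(k)$, placed at the same vertices as $N^\ve(k)$. The inclusions and the projections to eigenspaces make $I$ a graded module over the preprojective algebra. Indeed, for $1\le i\le n-2$ the two composites $I(i,k+1)\to I(i\pm1,k)\to I(i,k-1)$ agree, we have $I(0,k)=0$, and the composite $I^\ve(k+1)\to I(n-2,k)\to I^{-\ve}(k-1)$ vanishes.

The points of the fibres over $F$, for all $N$, are exactly the graded submodules of $I$. It remains to show $m_{N_\gamma}=m_\gamma$ and $I\cong I_{m_\gamma}$. Both claims are compatible with direct sums, so we may assume that $\gamma$ is a single sign or a single arc.

Let $\gamma=(x,\ve)$. The patterns of $V_{\min}$ and $V_{\max}$ are those of the paths $x-i$ and $x+i$ with sign $\ve$. Their monomials are $Z^\ve_{x-n+1}$ and $(Z^{-\ve}_{x+n-1})^{-1}$. The map $I(i,k)\to I(i+1,k-1)$ is injective, since $a$ does not change. The map $I(n-1,k)\to I(n-2,k-1)$ is injective unless $a=x+1$. So the socle lies in the line $I^\ve(x-n+2)$.

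Let $\gamma=[x,y]$. The pattern of $V_{\min}$ is the sum of the paths $y-i$ and $\max(x-i,y-2n+2+i)$, with opposite signs. That of $V_{\max}$ is the sum of $x+i$ and $\min(y+i,x+2n-2-i)$, with opposite signs. The monomials are $\bar Y_{r,x-r}$ and $\bar Y_{r,y+r}^{-1}$.

Write $S(a,b)=F_a+\theta F_b$. It equals $E$ if $a<x$ or $b<y$, it is $0$ if $a>y$, and it is $\C f$ otherwise. At a site with $i\le n-2$ the socle of $I$ lies in
\[
 \bigl(S(a-2,b)\cap S(a,b-2)\bigr)/S(a,b).
\]
This is zero unless $(a,b)=(x+1,y+1)$, that is $(i,k)=(r,x-r+1)$, and then it is a line. In the last column the socle is spanned by eigenvectors of $\theta$ in $S(a-2,a)/S(a,a)$. This space is $0$ or $\C f$, so there are none.

In both cases the socle shows that $I$ embeds in $I_{m_\gamma}$. In both cases the monomial of $V_{\max}$ has weight $w_0\lambda$, where $\lambda$ is the weight of $m_\gamma$. By \eqref{eq:A} the dimension vector of $I$ is $\lambda-w_0\lambda$. So the embedding is an isomorphism.
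\end{proof}

\begin{Lemma}\label{lem:dim}
If $\gamma$ is short, the image of $\pi_{N_\gamma}$ is $\overline{\cO_\gamma}$, and
\[
 \dim\X_N-\dim\cO_\gamma=d(N-N_\gamma,m_\gamma).
\]
\end{Lemma}

\begin{proof}
The image contains $\cO_\gamma$. Let $\cO_\delta$ be its dense orbit. By Lemma~\ref{lem:fibre}, $\delta$ is short and $N_\delta\le N_\gamma$. The dimensions of $V_{\min}$ and of its eigenspaces are ranks of maps of vector bundles on $\Fl_\nu$. They can only drop under specialization, so $N_\gamma\le N_\delta$. Hence $m_\gamma=m_\delta$ and $\gamma=\delta$. The fibres of $\pi_{N_\gamma}$ over $\cO_\gamma$ are points, so the formula holds for $N=N_\gamma$.

By \eqref{eq:dim}, both sides are polynomials in $v=N-N_\gamma$. The derivative of $d(v,m_\gamma)$ in $v_{i,k}$ is $u_{i,k-1}(m_N)+u_{i,k+1}(m_N)$. The derivatives of \eqref{eq:dim} in $N(i,k)$, for $1\le i\le n-2$, and in $N^\ve(k)$ are
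\begin{gather*}
 \sum_{s=\pm1}\bigl(N(i-1,k+s)+N(i+1,k+s)-N(i,k)-N(i,k+2s)\bigr),\\
 \sum_{s=\pm1}\bigl(N(n-2,k+s)-N^\ve(k)-N^{-\ve}(k+2s)\bigr).
\end{gather*}
These are the same sums of two exponents of $m_N$.
\end{proof}

Let $C_\delta$ be the intersection cohomology complex of $\overline{\cO_\delta}$, normalized to be perverse. For $F\in\cO_\gamma$ put
\[
 p_{\gamma\delta}(t)=\sum_j\dim\mathcal H^j(C_\delta)_F\;t^{j+\dim\cO_\gamma}.
\]
Pulling back to complete flags, we see that $t^{\dim\cO_\delta-\dim\cO_\gamma}p_{\gamma\delta}(t)$ is a Kazhdan--Lusztig--Vogan polynomial \cite{LV} of $U(\dim E^+,\dim E^-)$, evaluated at $t^2$. It does not depend on $n$.

The stabilizers are connected. So by the decomposition theorem \cite{BBD}, the complex $\pi_{N*}\C[\dim\X_N]$ is a sum of shifts of the $C_\delta$. Writing $t$ for the shift $[-1]$, we denote its class by
\[
 \Theta_N=\sum_\delta a_{N\delta}(t)\,C_\delta .
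\]
Verdier duality gives $a_{N\delta}(t)=a_{N\delta}(t^{-1})$. By Lemma~\ref{lem:fibre}, only short $\delta$ occur.

\begin{Theorem}\label{thm:all}
For every short clan $\gamma$ we have
\[
 \chi_{q,t}(L(m_\gamma))=\sum_Na_{N\gamma}(t)\,m_N,\qquad
 M(m_\gamma)=\sum_{\delta\ \mathrm{short}}p_{\gamma\delta}(t)\,L(m_\delta),
\]
where $N$ and $\delta$ have the content and signature of $\gamma$.
\end{Theorem}

\begin{proof}
Put $\Lambda_\delta=\sum_Na_{N\delta}(t)m_N$. Taking stalks at $F\in\cO_\gamma$ gives
\[
 t^{\dim\cO_\gamma-\dim\X_N}P_t(\pi_N^{-1}(F))=\sum_\delta p_{\gamma\delta}(t)\,a_{N\delta}(t).
\]
Multiply by $m_N$ and sum over $N$. By the two lemmas, \eqref{eq:A} and Theorem~\ref{thm:known}(1), we get
\[
 \chi_{q,t}(M(m_\gamma))=\sum_{\delta\text{ short}}p_{\gamma\delta}(t)\,\Lambda_\delta .
\]
Here $p_{\gamma\gamma}=1$, and $p_{\gamma\delta}\in t^{-1}\Z[t^{-1}]$ for $\delta\ne\gamma$. If $p_{\gamma\delta}\ne0$, then $\cO_\gamma$ lies in the image of $\pi_{N_\delta}$, so $N_\delta\ge N_\gamma$ and $m_\delta\le m_\gamma$.

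Inverting this unitriangular system, we see that $\Lambda_\gamma$ is the character of an element of $M(m_\gamma)+\sum_{m'<m_\gamma}t^{-1}\Z[t^{-1}]M(m')$. Its coefficients are invariant under $t\mapsto t^{-1}$. By Theorem~\ref{thm:known}(2), this element is $L(m_\gamma)$.
\end{proof}

\section{Ladder modules}\label{sec:ladder}

Throughout this section we fix $\eta\in\{0,1,-1\}$.

Two sites are \emph{adjacent} if they differ by $(\pm1,\pm1)$ or $(0,\pm2)$, with independent signs. This triangulates the strip $0\le i\le n-1$. Given a pattern $N$, a site is \emph{black} if $N(i,k)+\eta$ is odd, and \emph{white} otherwise. A \emph{region} is a maximal connected set of sites of one shade.

In each triangle that has both shades, join the midpoints of the two edges whose ends differ in shade. We obtain disjoint \emph{curves} separating the regions. They meet column $0$ at the heights $x$ for which $\nu_x$ is odd.

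\begin{Definition}
(1) A pattern $N$ is \emph{narrow} if $N(i,k)-N(i,k+2)\le2$ for all sites.

(2) Put
\[
 h(k)=\eta+N^+(k)-N^-(k),\qquad \kappa(k)=(-1)^{\lfloor N(n-1,k)/2\rfloor}h(k).
\]
We call $N$ \emph{admissible} if it is narrow, $|h(k)|\le1$ for all $k$, and $\kappa(k)=\kappa(k')$ whenever $(n-1,k)$ and $(n-1,k')$ lie in one region.

(3) Let $N$ be admissible. The \emph{charge} of a region, and of its sites, is the common value of $\kappa$ if the region meets the last column. Otherwise it is $0$. Thus the charge is nonzero exactly for the black regions meeting the last column. We set
\[
 l(N)=\#\{\text{regions of charge $0$ which do not meet column $0$}\}.
\]

(4) The \emph{type} of an admissible $N$ consists of the charges of the sites in column $0$, and the partition, by regions, of the black sites of charge $0$ in column $0$.
\end{Definition}

The content and the type determine $h(k)$ for $k\ll0$, and hence the signature.

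From now on we allow a degenerate arc $[x,x]$, meaning the pair of signs $(x,+)$, $(x,-)$.

\begin{Definition}
A \emph{ladder} is a short clan $\gamma$ consisting of arcs $[x_j,y_j]$ with
\[
 x_1<\dots<x_s,\qquad y_1<\dots<y_s,\qquad x_j\le y_j,
\]
and of further signs, called \emph{free}, subject to two conditions.
\begin{enumerate}
\item No free sign lies in an interval $[x_j,y_j]$, and free signs at the same point are equal.
\item For odd $k$, let $h_\gamma(k)$ be $\eta$ plus the sum of the free signs at points $x>k$. Then $|h_\gamma(k)|\le1$ for all $k$, and $h_\gamma(x_j-1)=0$ for all $j$.
\end{enumerate}
Put $\rho_\gamma(k)=\#\{j\mid x_j<k<y_j\}$ and $\nu_{>k}=\sum_{x>k}\nu_x$. The \emph{type} of $\gamma$ is defined as follows. The site $(0,k)$ has charge $(-1)^{\lfloor\nu_{>k}/2\rfloor}h_\gamma(k)$. The black sites of charge $0$ are then those with $\rho_\gamma(k)$ odd. Two of them, $(0,k)$ and $(0,k')$, are in the same block if $\rho_\gamma(k)=\rho_\gamma(k')$ and $\rho_\gamma$ takes no smaller value between $k$ and $k'$.
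\end{Definition}

The name follows the type $A$ notion of \cite{LM}. A monomial $\prod_jY_{r_j,k_j}$ with $r_j\le n-2$ has the arcs $[k_j+r_j,\,k_j-r_j+2n-2]$. They form a ladder, for $\eta=0$, when $k_{j+1}-k_j\ge|r_{j+1}-r_j|+2$. A Kirillov--Reshetikhin monomial at a spin vertex gives alternating free signs, which also form a ladder for $\eta=0$.

\begin{Lemma}\label{lem:type}
If $\gamma$ is a ladder, then $N_\gamma$ is admissible and has the type of $\gamma$.
\end{Lemma}

\begin{proof}
We use the coordinates $(a,b)$. Adjacent sites differ by $\pm(2,0)$, $\pm(0,2)$ or $\pm(2,2)$. By a \emph{line} we mean the set of sites with a given $a$; it joins the site $(0,a)$ of column $0$ to the last column. Put
\begin{align*}
 g(a,b)&=\#\{j\mid x_j<a<y_j<b\}\\
 &=\min\bigl(\#\{x_j<a\},\#\{y_j<b\}\bigr)-\#\{y_j<a\}.
\end{align*}
The second expression shows that $g$ changes by at most $1$ between adjacent sites. Along a line, $g$ increases weakly from $0$ in the last column to $\rho_\gamma(a)$ in column $0$. From the proof of Lemma~\ref{lem:fibre},
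\begin{align*}
 N_\gamma&=\nu_{>a}+\rho_\gamma(a)-g(a,b)\\
 &=\#\{\text{free signs above }a\}+\#\{y_j>a\}+\max\bigl(\#\{x_j>a\},\#\{y_j>b\}\bigr).
\end{align*}

Pass from $(a,b)$ to $(a+2,b+2)$. If $a+1$ carries a free sign, then $\rho_\gamma(a)=\rho_\gamma(a+2)=0$, and $N_\gamma$ drops by $\nu_{a+1}\le2$. Otherwise only the last two terms drop, each by at most $1$. So $N_\gamma$ is narrow.

We have $N_\gamma+\eta\equiv h_\gamma(a)+g(a,b)\bmod2$. If $\rho_\gamma(a)>0$, then $h_\gamma$ vanishes at $a$ and $a\pm2$. Hence there are two kinds of black sites, never adjacent to each other: those on a line with $h_\gamma(a)\ne0$, and those with $g$ odd. The second kind does not occur in the last column.

At the end of the line $a$ in the last column, $h$ equals $h_\gamma(a)$. If $h_\gamma(a)\ne0$, then $N_\gamma=\nu_{>a}$ on the whole line. Between two neighbouring lines of this kind, $\gamma$ has either nothing or two equal free signs, so $\kappa$ has the same value on both. Thus $N_\gamma$ is admissible, and its charges are as stated.

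The regions of the second kind are the components of the sets $\{g=c\}$ with $c$ odd. A chain of adjacent sites from $(0,k)$ to $(0,k')$ meets every line in between. Since $g\le\rho_\gamma(a)$, such a chain inside $\{g=c\}$ forces $\rho_\gamma\ge c$ between $k$ and $k'$.

Conversely, suppose $\rho_\gamma(a),\rho_\gamma(a+2)\ge c$. On each of the two lines, $\{g=c\}$ is a nonempty interval. Run through the edges joining the two lines, starting at the last column. The sum of the values of $g$ at the two ends starts at $0$, grows in steps of at most $1$, and ends at a value $\ge2c$. So some edge has sum $2c$, and then $g=c$ at both of its ends. The two intervals are therefore connected. This gives the stated partition.
\end{proof}

\subsection{Merges and splits}

Fix $E$ and $\theta$. For a composition $\beta$ of $\dim E$, let $\Fl_\beta$ be the variety of flags with steps $\beta$, listed from the smallest subspace on. A content is read as a composition in order of decreasing $x$, omitting zeros. Let $\cM_\beta$ be the free $\Z[t^{\pm1}]$-module whose basis consists of the intersection cohomology complexes of the $K$-orbit closures in $\Fl_\beta$.

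Forgetting one subspace gives a Grassmannian bundle $\pr\colon\Fl_\beta\to\Fl_{\beta'}$, say of relative dimension $e$. We call $\pr_*$ a \emph{merge} and $\pr^*[e]$ a \emph{split}. Their matrix entries lie in $\Z_{\ge0}[t^{\pm1}]$ and are invariant under $t\mapsto t^{-1}$. A split sends basis elements to basis elements. By base change, operations on disjoint parts commute. For complete flags, a merge followed by the opposite split is the action of a Kazhdan--Lusztig generator in the module of \cite{LV}.

The last column of $\X_N$ ranges over a closed orbit. To pass from column $i+1$ to column $i$, we insert the spaces $V(i,k)$ and then forget the spaces $V(i+1,k)$. So $\Theta_N$ is obtained from the class of a closed orbit by performing one split or merge for each triangle. A triangle involving a part $0$ acts as the identity.

Let $\cJ=(\cJ_\beta)$ be the smallest family of submodules which is stable under merges and splits, and has $\cJ_\beta=\cM_\beta$ whenever $\beta$ has a part $\ge3$. Then
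\begin{equation}\label{eq:wide}
 \Theta_N\in\cJ\quad\text{if $N$ is not narrow.}
\end{equation}

A cotangent vector at a flag is an endomorphism $\xi$ of $E$ sending each subspace of the flag into the next smaller one. For a complex $C$, let $\cN(C)$ be the set of all $\xi$ occurring in its singular support. Let $\cJ'_\beta$ be the span of the basis elements $C$ such that $\dim\ker\xi\ge3$ for all $\xi\in\cN(C)$.

\begin{Lemma}\label{lem:nonzero}
The family $\cJ'$ is stable under merges and splits, and contains $\cJ$. If $\gamma$ is a ladder, then $C_\gamma\notin\cJ'$.
\end{Lemma}

\begin{proof}
The estimates of singular supports for proper direct images and smooth inverse images \cite[5.4.4, 5.4.5]{KS} give $\cN(\pr_*C)\subset\cN(C)$ and $\cN(\pr^*C)=\cN(C)$. This proves stability. A cotangent vector of $\Fl_\beta$ has $\dim\ker\xi\ge\max_j\beta_j$, so $\cJ\subset\cJ'$.

The singular support of $C_\gamma$ contains the conormal space of $\cO_\gamma$ at a point $F$. It consists of the $\xi$ with $\xi F_k\subset F_{k+2}$ for all $k$ and $\theta\xi=-\xi\theta$. We construct such a $\xi$ with $\dim\ker\xi\le2$.

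Go through the arcs and free signs of $\gamma$ in decreasing order. We distribute a basis of eigenvectors of $\theta$ into two chains, in each of which the eigenvalues alternate. Let $s_1,s_2$ be the eigenvalues that the chains require next. We start with $s_1+s_2=-2\eta$, and we keep $s_1+s_2=-2h_\gamma$.

At a free sign $\ve$ we have $h_\gamma\ne\ve$, so one chain requires $\ve$, and we append the vector to it. Two free signs at one point go to different chains. At an arc with basis $f,\theta f$ we have $h_\gamma=0$, and we append $f+\theta f$ and $f-\theta f$, one to each chain.

Let $\xi$ send each vector to its predecessor in its chain, and the first vectors to $0$. Then $\theta\xi=-\xi\theta$ and $\dim\ker\xi\le2$. If an arc directly follows an arc with basis $f',\theta f'$, then $\xi f=f'$ and $\xi\theta f=-\theta f'$; here both ends of the earlier arc are strictly higher than the corresponding ends of the later one. In all other cases the predecessors belong to signs and arcs lying entirely above the current one. Hence $\xi F_k\subset F_{k+2}$.
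\end{proof}

We now work modulo $\cJ$, so only parts $1$ and $2$ matter. A \emph{slide} is the operation $(2,1)\to(1,1,1)\to(1,2)$ on two neighbouring parts, or the reverse operation.

\begin{Lemma}\label{lem:TL}
\textup{(1)} Opposite slides are inverse to each other modulo $\cJ$. Slides identify all $\cM_\beta/\cJ_\beta$ with the same number of parts $1$, in a consistent way. Modulo $\cJ'$ they are bijections between the bases.

\textup{(2)} Under this identification, a split $(2)\to(1,1)$ or a merge $(1,1)\to(2)$ depends only on its position among the parts $1$. Drawn as a cup and a cap respectively, these operations satisfy the Temperley--Lieb relations, with value $[2]$ for a closed loop.
\end{Lemma}

\begin{proof}
(1) Consider the composite $(2,1)\to(1,2)\to(2,1)$. It is the convolution with the space of triples $P\supset\ell\subset P'$ in a three dimensional subquotient, where $P,P'$ are planes and $\ell$ is a line. This space is the blow-up of the space of pairs $(P,P')$ along the diagonal. So the kernel of the convolution is $\C[2]\oplus\C_{\mathrm{diag}}$. The composite is thus the identity plus an operator factoring through the part $3$. The other order is dual.

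Two sequences of slides with the same ends differ by cancelling opposite slides and commuting disjoint ones. So the identification is consistent. Mutually inverse matrices over $\Z_{\ge0}[t^{\pm1}]$ are monomial, with powers of $t$ as entries. Invariance under $t\mapsto t^{-1}$ makes them permutation matrices.

(2) An operation commutes with the slides that do not involve its parts. So it suffices to compare the splits of two neighbouring parts $2$. Follow each of $(2,2)\to(2,1,1)$ and $(2,2)\to(1,1,2)$ by the slide to $(1,2,1)$. Both composites equal $(2,2)\to(1,1,1,1)\to(1,2,1)$. Reversing all arrows gives the claim for merges.

The composite $(2)\to(1,1)\to(2)$ is $[2]$, since the fibre is $\mathbb P^1$. A zigzag is a slide, hence the identity. Cups and caps at disjoint places commute.
\end{proof}

A closed orbit of $\theta$-stable flags is described by a \emph{word} $w$, which lists the traces of $\theta$ on the steps. A part $1$ gives a \emph{thin} letter $\pm1$. A part $2$ gives a \emph{thick} letter $0$ or $\pm2$. We use the word also for the class of the orbit. Showing only the letters concerned, we have
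\begin{equation}\label{eq:rules}
 \text{split: }(2\ve)\mapsto(\ve,\ve),\qquad
 \text{merge: }(\ve,\ve)\mapsto[2]\,(2\ve),\quad(\ve,-\ve)\mapsto(0).
\end{equation}
Indeed, the orbit $(\ve,\ve)$ is the full preimage of the orbit $(2\ve)$, and $(\ve,-\ve)$ maps isomorphically onto $(0)$. Therefore slides act, modulo $\cJ$, by
\begin{equation}\label{eq:slides}
 (2\ve,-\ve)\leftrightarrow(\ve,0),\qquad
 (0,\ve)\leftrightarrow(-\ve,2\ve),\qquad
 (2\ve,\ve)\leftrightarrow(\ve,2\ve).
\end{equation}
In the last rule both sides lie in $\cJ$, being splits of a part $3$.

Consider a gap of a word, that is, a place between two letters or at either end. Let $h$ be $\eta$ plus the sum of the preceding letters, and let $c$ be the sum of the preceding parts. The \emph{charge} of the gap is $(-1)^{\lfloor c/2\rfloor}h$. The thin letters divide the gaps into \emph{intervals}, which are black or white according as $h$ is odd or even. We call the word \emph{good} if $|h|\le1$ everywhere and the charge is constant on each interval.

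A \emph{pair} $(D,w)$ of content $\nu$ consists of the following.
\begin{itemize}
\item A noncrossing partial matching $D$ of the points $x$ with $\nu_x=1$, drawn by cups, with no unmatched point inside a cup.
\item A word $w$ whose thick letters come first, with one thin letter for each unmatched point.
\end{itemize}
Applying the cups of $D$ to $w$ gives an element $\langle D,w\rangle\in\cM_\nu/\cJ_\nu$. The pair is \emph{reduced} if its thin letters alternate in sign.

Join the unmatched points to the thin letters. Together with the cups, this cuts a strip into regions. If $w$ is good, the regions touching $w$ take the charges of its intervals, and the others get charge $0$. So $(D,w)$ has a type, just as an admissible pattern does.

\begin{Lemma}\label{lem:reduce}
\textup{(1)} Every pair can be replaced by a reduced pair without changing $\langle D,w\rangle$, whether $w$ is good, or the type. A reduced pair with a good word is determined by its type.

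\textup{(2)} For a narrow $N$ there are a reduced pair $(D,w)$ and $c\ge0$ such that $\Theta_N\equiv[2]^c\langle D,w\rangle$ modulo $\cJ$, and such that $w$ is good if and only if $N$ is admissible. In that case $c=l(N)$, and $(D,w)$ has the type of $N$.
\end{Lemma}

\begin{proof}
We begin with two observations.

(a) \emph{The moves \eqref{eq:slides} preserve goodness and the charges of the intervals.} Let $h$ be the value before the two letters. The conditions at these letters hold, on either side of the first rule, exactly when $h=-\ve$. On either side of the second rule they hold exactly when $h=0$. For the third rule they never hold. The two outer gaps are unchanged.

(b) \emph{Replace neighbouring thin letters $\ve,\ve'$ by the thick letter $\ve+\ve'$. The new word is good if and only if the old word is good and the two outer intervals have equal charges.} To see this, list the possibilities in a good word. If the outer intervals are white, then $h=0$ and $\ve'=-\ve$. If they are black, then $h=-\ve$; their charges are equal for $\ve'=\ve$, and opposite for $\ve'=-\ve$. On the other side, a thick letter in a good word is $0$ with $h=0$, or $2\ve$ with $h=-\ve$.

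(1) If $w$ has neighbouring equal thin letters, write them as a cup applied to $(2\ve)$ by \eqref{eq:rules}. Then slide the new thick letter to the front. By (a) and (b), goodness is not affected. For a good word, this step unites two black regions of equal nonzero charge, so the type is unchanged. After finitely many steps the pair is reduced.

In a good reduced word, consecutive black intervals have opposite charges. So the charged regions correspond to the maximal runs of equal charge among the charged sites of column $0$. Thus the type determines the partition of all black sites of column $0$ into regions.

This partition determines $D$. Indeed, each point with $\nu_x=1$ borders exactly one black region. Consecutive stretches of this region along column $0$ are joined by cups. Its extreme points are joined by a cup if its charge is $0$, and are unmatched otherwise. Finally, the charges determine $h$ at every gap, and hence $w$.

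(2) The splits and merges which produce $\Theta_N$ from the word of the last column form a Temperley--Lieb diagram, namely the system of curves of $N$. By Lemma~\ref{lem:TL} we may evaluate it in three stages. First replace each closed curve by $[2]$. Then apply the caps, that is, the curves with both ends in the last column, from the innermost outwards. Finally apply the cups.

By \eqref{eq:rules} and \eqref{eq:slides}, each cap turns a word into a word or $[2]$ times a word. So we obtain $[2]^c\langle D,w\rangle$ for some pair, which we then reduce by (1).

Two intervals of the last column lie in the same region exactly when they are united at some stage of the capping. By (a) and (b), $w$ is good if and only if $N$ is admissible, and then the type is preserved.

In this case $c$ is the number of closed curves plus the number of caps that are black on the outside. Each region not meeting column $0$ lies directly inside a unique closed curve or cap, and this is a bijection. Inside a closed curve the charge is $0$. Directly inside a cap, the charge is $0$ exactly when the region is white. Hence $c=l(N)$.
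\end{proof}

\begin{Lemma}\label{lem:distinct}
Modulo $\cJ'$, each $\langle D,w\rangle$ is zero or a basis element. Distinct reduced pairs do not give the same basis element.
\end{Lemma}

\begin{proof}
The first claim holds because $\langle D,w\rangle$ is obtained from a word by slides and splits.

Let $(D,w)$ be reduced, and suppose that $\langle D,w\rangle$ is a basis element $C$. Apply the cap at two consecutive points. If $D$ joins them, we get $[2]\langle D',w\rangle$, where $D'$ is $D$ without this cup. Here $\langle D',w\rangle$ is a basis element, since $C\ne0$.

If $D$ does not join them, we get a basis element or zero, with no factor $[2]$. For either the cap straightens a zigzag, or it merges two opposite thin letters of $w$.

So $C$ determines which consecutive points are joined in $D$. If there are such points, we remove their cup and conclude by induction on the number of points. Otherwise $D$ has no cups, and $C$ is the class of the closed orbit $w$, which determines $w$.
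\end{proof}

\begin{Theorem}\label{thm:ladder}
For every ladder $\gamma$ we have
\[
 \chi_{q,t}(L(m_\gamma))=\sum_N(t+t^{-1})^{l(N)}\,m_N,
\]
where $N$ runs over the admissible patterns with the content and the type of $\gamma$. The monomials $m_N$ in this sum are distinct.
\end{Theorem}

\begin{proof}
Let $(D_0,w_0)$ be the reduced pair of $N_\gamma$. By Lemmas~\ref{lem:type} and~\ref{lem:reduce}, it is the unique reduced pair with a good word and the type of $\gamma$.

By Theorem~\ref{thm:all}, $C_\gamma$ occurs in $\Theta_{N_\gamma}$ with coefficient $1$. By Lemma~\ref{lem:nonzero}, it is nonzero modulo $\cJ'$. Lemma~\ref{lem:distinct} now gives $\langle D_0,w_0\rangle\equiv C_\gamma$ modulo $\cJ'$.

Let $N$ be any pattern with the content and signature of $\gamma$. The coefficient $a_{N\gamma}(t)$ can be read off modulo $\cJ'$. It is $0$ if $N$ is not narrow, by \eqref{eq:wide}. Otherwise $\Theta_N\equiv[2]^c\langle D,w\rangle$ as in Lemma~\ref{lem:reduce}(2). By Lemma~\ref{lem:distinct}, the coefficient is $[2]^c$ if $(D,w)=(D_0,w_0)$, and $0$ if not. Equality holds exactly when $N$ is admissible and has the type of $\gamma$, and then $c=l(N)$.
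\end{proof}

In particular, every nonzero $l$--weight space of a ladder module has dimension a power of $2$.

\begin{Example}
We take $\eta=0$.

(1) Let $\gamma$ be a single arc $[x,y]$. The patterns in the sum consist of two noncrossing paths from $x$ and $y$, with opposite signs, which meet. The number $l(N)$ counts how often they separate and meet again. For $D_4$ and $[0,2]$ we have $m_\gamma=Y_{2,-2}$, and there are $28$ patterns. Only one has $l(N)=1$. It consists of $(0,1,0,1)$ and $(2,1,2,1)$, and contributes $(t+t^{-1})Y_{2,0}Y_{2,2}^{-1}$. This agrees with the $D_4$ example in \cite[\S5]{N2}.

(2) The Kirillov--Reshetikhin module of level $s$ at a vertex $r\le n-2$ has, up to a shift, the arcs $[2j,2j+2(n-1-r)]$ for $1\le j\le s$. There are $2\min(s,n-1-r)$ points with $\nu_x=1$. The condition on the type says that the curves of $N$ join these points in nested pairs: the first to the last, the second to the last but one, and so on.
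\end{Example}

\begin{Remark}
A single arc or a single sign gives a fundamental module. The formula of \cite{N2} for standard modules is the twisted product of these special cases.
\end{Remark}

\section{Jacobi--Trudi determinants}

We recall the boxes of \cite[\S5]{N2}. For $1\le i\le n-1$ and odd $k$, they are
\begin{align*}
 z_{i,k}&=\bar Y_{i-1,k+i}^{-1}\bar Y_{i,k+i-1},&
 z_{\overline i,k}&=\bar Y_{i-1,k+2n-2-i}\bar Y_{i,k+2n-1-i}^{-1},\\
 z_{n,k}&=Y_{n-1,k+n}^{-1}Y_{n,k+n-2},&
 z_{\overline n,k}&=Y_{n-1,k+n-2}Y_{n,k+n}^{-1}.
\end{align*}
A \emph{column tableau} $(i_1,\dots,i_r)$ consists of an increasing sequence in $\{1,\dots,n-1\}$, then an alternating word in $n$ and $\overline n$, and then a subsequence of $(\overline{n-1},\dots,\overline1)$. For $x,y\in2\Z$ put $r=n-1-(y-x)/2$ and
\[
 e(x,y)=\sum_{(i_1,\dots,i_r)}\ \prod_{j=1}^rz_{i_j,x+1-2j}.
\]
This is $1$ for $r=0$ and $0$ for $r<0$. For $1\le r\le n-2$ it is the $q$--character of the fundamental module $L(Y_{r,x-r})=M(Y_{r,x-r})$, by \cite[\S5]{N2}.

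Let $\bx=\{x_1<\dots<x_s\}$ and $\by=\{y_1<\dots<y_s\}$ be sets of even integers, and put
\[
 \Delta(\bx,\by)=\det\bigl(e(x_i,y_j)\bigr)_{1\le i,j\le s}.
\]
Up to a spectral shift, the determinant $\chi_{\lambda/\mu}$ of \cite[\S2]{NN} is the case
\[
 x_j=2(j-\mu'_j),\qquad y_j=2(j-\lambda'_j+n-1),
\]
where $\lambda',\mu'$ are the conjugate partitions. Column $j$ of $\lambda/\mu$ has height at most $n-1$ exactly when $x_j\le y_j$. If all heights are at most $n$, then $x_j\le y_{j+1}$ for all $j<s$.

\begin{Lemma}\label{lem:B}
Let $B_{kk'}$ be $Z^+_kZ^-_{k'}+Z^-_kZ^+_{k'}$ for $k>k'$, $Z^+_kZ^-_k$ for $k=k'$, and $0$ for $k<k'$. Then
\[
 e(x,y)=\sum_{p_0=x,\ p'_0=y}U(p)\,U(p')\,B_{p_{n-1},\,p'_{n-1}} .
\]
\end{Lemma}

\begin{proof}
Take a column tableau. Let $p$ start at $x$ and go down at step $i$ exactly when $i$ occurs. Let $p'$ start at $y$ and go up at step $i$ exactly when $\overline i$ occurs. If they end at $k$ and $k'$, the alternating word has length $(k-k')/2$.

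If $i_j=i$, then $p_i=x+i-2j$, and the box is $\bar Y_{i-1,p_{i-1}}^{-1}\bar Y_{i,p_i}$. The product of these boxes is $U(p)Z^+_kZ^-_k$.

If $i_j=\overline i$, then $p'_i=x+2n-i-2j$, and the box is $\bar Y_{i-1,p'_{i-1}}\bar Y_{i,p'_i}^{-1}$. The product of these boxes is $U(p')$.

For $k>k'$ there are two alternating words. Their products telescope to $(Z^\ve_k)^{-1}Z^\ve_{k'}$, with $\ve=\pm$. For $k=k'$ there is only the empty word.
\end{proof}

From now on $\eta=0$, and $\nu_x=(x\in\bx)+(x\in\by)$. Let $\delta$ be a ladder of content $\nu$. Each point with $\nu_x=1$ carries a free sign, the lower end of an arc, or the upper end of an arc. Read the lower ends as opening brackets and the upper ends as closing brackets, and let $D_\delta$ be the resulting noncrossing matching. Its unmatched points are those with a free sign.

A matching $D$ is \emph{compatible} with $(\bx,\by)$ if each cup joins a point of $\bx$ to a point of $\by$, and the unmatched points, in increasing order, belong to $\by,\bx,\by,\bx,\dots$.

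\begin{Theorem}\label{thm:JT}
Suppose that $x_j\le y_{j+1}$ for all $j<s$. Then
\[
 \Delta(\bx,\by)=\sum_\delta\chi_q(L(m_\delta)),
\]
where $\delta$ runs over the ladders of content $\nu$ such that $D_\delta$ is compatible with $(\bx,\by)$.
\end{Theorem}

\begin{proof}
We keep $\bx$ and $\by$ fixed, let $n$ vary, and take the signature $(s,s)$.

\emph{Step 1: a linear form independent of $n$.}
Let $S^\ve_x$ be the sum of the monomials \eqref{eq:path} over all paths from $x$. By Theorem~\ref{thm:all} with $\dim E=1$, it equals $\chi_q(M(Z^\ve_{x-n+1}))$. Lemma~\ref{lem:B} gives
\[
 e(x,y)+e(y,x)=S^+_xS^-_y+S^-_xS^+_y .
\]
Use this to eliminate the entries $e(x,y)$ with $x\ge y$, and expand the determinant. We get $\Delta=\sum_\gamma b_\gamma\,\chi_q(M(m_\gamma))$. Here $\gamma$ runs over the clans of content $\nu$, the integers $b_\gamma$ do not depend on $n$, and the terms with $\gamma$ not short are zero.

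If $p_{\gamma\delta}\ne0$ and $\delta$ is short, then $\gamma$ is short, by Lemmas~\ref{lem:fibre} and~\ref{lem:dim}. So Theorem~\ref{thm:all} gives
\[
 \Delta=\sum_{\delta\text{ short}}c_\delta\,\chi_q(L(m_\delta)),\qquad
 c_\delta=\sum_\gamma b_\gamma\,p_{\gamma\delta}(1).
\]
The $c_\delta$ do not depend on $n$. Hence it suffices to prove the theorem for large $n$.

Define $\varphi\colon\cM_\nu\to\Z$ by $t\mapsto1$ and $C_\delta\mapsto c_\delta$. For every $n$ and every pattern $N$ of content $\nu$, the coefficient of $m_N$ in $\Delta$ is $\varphi(\Theta_N)$.

\emph{Step 2: $\varphi$ vanishes on $\cJ_\nu$.}
By Lemma~\ref{lem:B}, the Cauchy--Binet formula and the Lindstr\"om--Gessel--Viennot lemma,
\begin{equation}\label{eq:LGV}
 \Delta=\sum_{P,P'}U(P)\,U(P')\,\det\bigl(B_{k_ik'_j}\bigr)_{i,j}.
\end{equation}
Here $P$ and $P'$ run over the families of disjoint paths starting at $\bx$ and at $\by$. Their endpoints are $k_1<\dots<k_s$ and $k'_1<\dots<k'_s$. Each monomial on the right is $m_N$, where $N$ is the sum of the paths in $P$ and $P'$ with some signs. Such an $N$ is narrow. So $\varphi(\Theta_N)=0$ if $N$ is not narrow.

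Any sequence of merges and splits leading from a closed orbit to $\cM_\nu$ is realized by a pattern, for all large $n$. To see this, build the paths from column $0$, reading the sequence backwards. To divide a group of coinciding paths, let its upper part and all higher paths go up, and let the rest go down. To unite two neighbouring groups, let the upper one and all higher paths go down, and the rest go up, until the two groups meet. Steps in which all paths go up change nothing.

For large $n$ the elements $\Theta_{N_\delta}$ are unitriangular in the $C_\delta$, so they span each $\cM_\beta$. It follows that $\cJ_\nu$ is spanned by elements $\Theta_N$ with $N$ not narrow. Hence $\varphi(\cJ_\nu)=0$.

\emph{Step 3: for every pair $(D,w)$,}
\begin{equation}\label{eq:phi}
 \varphi\langle D,w\rangle=(\text{$w$ is good and $D$ is compatible}).
\end{equation}
Realize $\langle D,w\rangle$ by a pattern $N$, as in Step 2. Its last column has the word $w$, and its curves form the diagram $D$. In particular, every curve starts in column $0$.

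A way of writing $N$ as the sum of $P$ and $P'$ amounts to assigning each step used by only one path to one of the two families. Along a curve the family must change exactly where the curve turns back. At the ends in column $0$ the family is prescribed. A cup turns back an odd number of times, and a curve crossing the strip an even number of times.

So there is at most one $(P,P')$. It exists exactly when every cup joins $\bx$ to $\by$. In that case each thin letter of $w$ is an endpoint of $P$ or of $P'$ according as its unmatched point lies in $\bx$ or in $\by$. The thick letters are the common endpoints, and they are the highest.

The hypothesis gives $\#\{y_j<k\}\le\#\{x_j<k\}+1$ for all $k$. Remove $\bx\cap\by$ and the cups. No cup passes over an unmatched point, so the same inequality holds for the unmatched points. Therefore $k_j<k'_{j+1}$ for all $j$, and the determinant in \eqref{eq:LGV} is $\prod_jB_{k_jk'_j}$.

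This product is nonzero exactly when the unmatched points alternate as required. It is then the sum, with coefficients $1$, of the monomials belonging to the words
\[
 (0,\dots,0,\ve_1,-\ve_1,\ve_2,-\ve_2,\dots).
\]
These are precisely the good words whose thick letters come first. This proves \eqref{eq:phi}.

\emph{Step 4: conclusion.}
Take $n$ so large that all clans of content $\nu$ are short. We claim that every admissible $N$ has the type of a unique ladder $\delta$.

Define $h_\delta(k)$ as $(-1)^{\lfloor\nu_{>k}/2\rfloor}$ times the charge of $(0,k)$. At a point $x$ next to a charged site, $h_\delta$ jumps by $\pm\nu_x$. We put $\nu_x$ equal free signs there, accordingly.

The other points with $\nu_x=1$ are matched by curves which bound black regions of charge $0$. These curves enclose no charged site. Take their lower ends, together with the remaining points with $\nu_x=2$, as the lower ends of the arcs. Define the upper ends likewise, and pair the two sequences in increasing order. The result is a ladder with the type of $N$. It is unique by Theorem~\ref{thm:ladder}.

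Let $w_\delta$ be the good word, with thick letters first, whose charges are those of $\delta$. The pair $(D_\delta,w_\delta)$ has the type of $\delta$. By Lemma~\ref{lem:reduce}, $\Theta_N\equiv[2]^{l(N)}\langle D_\delta,w_\delta\rangle$ modulo $\cJ$. So by \eqref{eq:phi}, the coefficient of $m_N$ in $\Delta$ is $2^{l(N)}$ if $D_\delta$ is compatible, and $0$ otherwise.

If $N$ is not admissible, the coefficient is $0$, by Step 2, Lemma~\ref{lem:reduce} and \eqref{eq:phi}. By Theorem~\ref{thm:ladder}, the right hand side of the theorem has the same coefficients.
\end{proof}

Call $(y,x)$ a \emph{valley} if $y\in\by\setminus\bx$, $x\in\bx\setminus\by$, $y<x$, and no point with $\nu=1$ lies between them. \emph{Exchanging} the valley means moving $y$ into $\bx$ and $x$ into $\by$.

\begin{Corollary}\label{cor:JT}
\textup{(1)} If all columns of $\lambda/\mu$ have height at most $n$, then $\chi_{\lambda/\mu}$ is the $q$--character of a direct sum of pairwise nonisomorphic ladder modules.

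\textup{(2)} Suppose that all heights are at most $n-1$. Then $\chi_{\lambda/\mu}$ is the $q$--character of a simple module if and only if, for every valley, the sets $\bx',\by'$ obtained by exchanging it have $y'_j-x'_j>2n-2$ for some $j$. This holds in particular when $\mu=\emptyset$.
\end{Corollary}

\begin{proof}
Part (1) is a special case of the theorem.

For (2), the ladder $\gamma$ with arcs $[x_j,y_j]$ occurs in the sum. Exchange a valley, and let $\gamma'$ have the arcs $[x'_j,y'_j]$. The two exchanged points form a cup of $D_{\gamma'}$, and every other cup opens in $\bx$ and closes in $\by$. So $\gamma'$ also occurs, provided it is short.

Conversely, suppose that some $\delta\ne\gamma$ occurs. Just above a lowest unmatched point of $D_\delta$ we would have $\#\{y_j<k\}>\#\{x_j<k\}$, contrary to $x_j\le y_j$. So there is no unmatched point. Since $\eta=0$, the ladder $\delta$ has no free signs at all.

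Now $\rho_\delta(k)$ is the number of cups of $D_\delta$ over $k$. Compatibility gives
\[
 \rho_\delta(k)\ge\#\{x_j<k\}-\#\{y_j<k\}=\rho_\gamma(k),
\]
and the difference is even. Among the $k$ with $\rho_\delta(k)>\rho_\gamma(k)$, choose one with $\rho_\gamma(k)$ minimal. Both functions change by $\pm1$ exactly at the points with $\nu=1$, so $k$ lies inside a valley. Exchanging this valley gives $\gamma'$ with $\rho_{\gamma'}\le\rho_\delta$. Since the content is fixed, the $j$-th arc of $\gamma'$ is then contained in the $j$-th arc of $\delta$. Hence $\gamma'$ is short.

If $\mu=\emptyset$, then $\bx=\{2,4,\dots,2s\}$ and $y_1\ge2$, so there is no valley.
\end{proof}

\begin{Example}
Let $\lambda'=(n-1,n-2)$ and $\mu'=(1,0)$. The diagram is connected, and both columns have height $n-2$. We have $\bx=\{0,4\}$ and $\by=\{2,6\}$, so
\[
 \chi_{\lambda/\mu}=\chi_q\bigl(L(Y_{n-2,2-n}Y_{n-2,6-n})\bigr)+\chi_q\bigl(L(Y_{n-3,3-n}Y_{n-3,5-n})\bigr).
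\]
Thus the irreducibility expected in \cite[\S2]{NN} fails for every $n\ge4$.

For $n=4$ the failure can also be seen directly. The determinant is $e(0,2)e(4,6)-e(4,2)$. The ordinary character of the first term is invariant under triality. That of the second term is the character of $\bigwedge^4\C^8\oplus\bigwedge^2\C^8\oplus\C$, which is not invariant. But the character of $L(Y_{2,-2}Y_{2,2})$ is invariant. In dimensions, the decomposition reads $29^2-99=707+35$.
\end{Example}

\end{document}
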